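\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\tip}{\mathrm{end}}
\newcommand{\Ext}{\mathrm{Ext}}
\newtcolorbox{problem}[1]{colback=gray!10!white,colframe=gray!50!black,title={#1}}

\title{A Constant-Factor Approximation for Metric Freeze-Tag\\ in Time $n^{O(\log^{\eps} n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Freeze-Tag Problem, one active robot has to wake up a swarm in a metric space, and each robot joins the effort once it is awake. The best published approximation ratio for $n$ robots is $O(\sqrt{\log n})$, while only factors below $5/3$ are known to be NP-hard. We give a constant-factor approximation for all metrics. For every fixed $\eps>0$, it runs in expected time $n^{O(\log^{\eps}n)}$.

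The algorithm builds on the randomized rounding over dynamic programs of Bamas, Li and Rohwedder. We use their type of relaxation, but round it in a new way that reuses a typical robot only a constant number of times.

With the same running time we obtain one schedule that is within a constant of optimal for all monotone symmetric norms of the wake-up times. We also obtain a constant-factor approximation for the Degree-Bounded Minimum Diameter Spanning Tree Problem.
\end{abstract}

\section{Introduction}

\emph{Freeze-Tag} models a task that speeds up as it proceeds. A swarm of robots sleeps in a metric space, and one robot is awake. An awake robot moves at unit speed and wakes another by reaching it, after which both are free to move. The goal is to have everybody awake as early as possible. Arkin, Bender, Fekete, Mitchell and Skutella~\cite{ABFMS} introduced the problem and observed that it amounts to finding a binary spanning tree of minimum radius. \emph{Randomized rounding over dynamic programs} is a recent framework of Bamas, Li and Rohwedder~\cite{BLR} for finding recursively built solutions under many packing constraints. In this paper we adapt that framework to Freeze-Tag.

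Let $V$ be a set of $n$ robots with a metric $d$, where distinct robots may be at distance zero, and let $s\in V$ be the robot that is awake. A \emph{wake-up tree} is an arborescence on distinct robots in which the root has at most one child and every other vertex has at most two. The root is $s$ unless we say otherwise. The children of $v$ are the next targets of $v$ and of the robot that woke $v$. The \emph{wake-up time} of $v$ is the length of the tree path to $v$. The \emph{height} of an arborescence is the maximum length of a path from its root.

\begin{problem}{The Freeze-Tag Problem}
\textbf{Input:} A metric space $(V,d)$ of $n$ robots and a source $s\in V$.\\[3pt]
\textbf{Output:} A wake-up tree that spans $V$ and has minimum height $\OPT$.
\end{problem}

The problem is NP-hard to approximate within less than $5/3$, and a ratio of $O(\log n)$ is easy~\cite{ABFMS}. K\"onemann, Levin and Sinha~\cite{KLS} achieved $O(\sqrt{\log n})$ in polynomial time, which is still the best published ratio for general metrics; see~\cite{BCGH}. To our knowledge, it has been open whether a constant ratio is possible even in quasi-polynomial time. We show that it is.

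\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a constant $\alpha$ and a randomized algorithm that, in expected time $n^{O(\log^{\eps}n)}$, returns a spanning wake-up tree of height at most $\alpha\cdot\OPT$.
\end{theorem}

The bound on the height holds in every run. Running times omit a factor polynomial in the bit length of the distances, and constants hidden in $O(\cdot)$ may depend on $\eps$. We have not optimized $\alpha$, and it is very large.

By Theorem~\ref{thm:main}, no super-constant factor can be NP-hard, unless NP has algorithms of expected running time $n^{O(\log^\eps n)}$ for every $\eps>0$. Our running time is, however, not polynomial. Whether a constant ratio is possible in polynomial time remains open.

\subsection{Applications to other objectives}

Let $\OPT_k$ be the minimum height of a wake-up tree with at least $k$ robots. One tree can compete with all of these values at once.

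\begin{theorem}\label{thm:allk}
For every fixed $\eps>0$, one can compute in expected time $n^{O(\log^{\eps}n)}$ a spanning wake-up tree in which, for every $k\le n$, at least $k$ robots are awake by time $O(\OPT_k)$.
\end{theorem}

In any wake-up tree, the $k$th smallest wake-up time is at least $\OPT_k$. Hence our tree is a constant-factor approximation for the average wake-up time, and for every monotone symmetric norm of the wake-up times.

\subsection{Applications to degree-bounded spanning trees}

\begin{problem}{The Degree-Bounded Minimum Diameter Spanning Tree Problem}
\textbf{Input:} A metric space $(V,d)$ of $n$ points and an integer $b_v\ge 3$ for every $v\in V$.\\[3pt]
\textbf{Output:} A spanning tree of minimum diameter in which every $v$ has degree at most $b_v$.
\end{problem}

\begin{theorem}\label{thm:degree}
For every fixed $\eps>0$, the problem above has a constant-factor approximation that runs in expected time $n^{O(\log^{\eps}n)}$. No degree bound is violated.
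\end{theorem}

For a uniform bound $b$, the ratio obtained in~\cite{KLS} is $O(\sqrt{\log_b n})$, in polynomial time.

\subsection{Overview of our algorithm}

The key idea of~\cite{BLR} is to view a solution as a labeled recursion tree of small depth. The relaxation has a variable for each labeled path from the root, and it imposes the packing constraints anew below every such path. It is then rounded from the top down.

We apply this idea with robots as labels. An optimal wake-up tree can be rearranged into a perfect $B$-ary tree, for a constant $B$, in which each robot occurs at most twice per level. The relaxation then describes a random walk from the source. Whatever its past, the position of the walk $j$ levels later is spread over about $B^j$ robots. The rounding of~\cite{BLR} violates packing constraints by a super-constant factor. For us this means robots of super-constant degree, so we need a different rounding. It has two parts.

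The first part builds \emph{amplifiers}. If we sample only two of the $B$ children of each node, collisions between branches become so unlikely that their probabilities sum to a small constant. After pruning we have a true tree of bounded degree. With $h$ levels remaining, it wakes $2^{\Omega(h)}$ robots. This is only a small power of the $B^h$ robots that are available.

The second part recovers the loss. The robots woken by an amplifier walk back to where it started, which is cheap because the metric is symmetric. There are enough of them to follow \emph{all} branches through the next $\Omega(h)$ levels, and even to oversample. On each branch we start a new amplifier. Since $h$ shrinks geometrically, every level is crossed only a constant number of times. We begin with a surplus of branches and halve it in each stage. This keeps the expected number of uses of a robot constant.

Remembering the entire past of the walk would give an LP of size $n^{O(\log n)}$. Following~\cite{BLR}, we skip levels to save space. Amplifiers are built on $\lceil1/\eps\rceil$ nested scales, so that only $O(\log^\eps n)$ positions need to be remembered.

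\subsection{Related works}

Better ratios are known in special metrics. These include a constant for stars and an approximation scheme in fixed dimension~\cite{ABFMS}, as well as a constant for unweighted graphs with one robot per vertex~\cite{ABGHM}. Recent work studies worst-case wake-up times in the plane~\cite{BCGH}, and exact exponential algorithms and a variant in which robots return home~\cite{Return}.

The relaxation of~\cite{BLR} continues a line of work on lifted LPs for directed trees~\cite{BCG,Rothvoss,Guo}. Top-down sampling with a second-moment analysis goes back to Garg, Konjevod and Ravi~\cite{GKR}. Bamas and Rohwedder~\cite{BR} also round a path LP by sampling and pruning, for max-min degree arborescences. Two further tools are standard: lowering degrees by chaining siblings in order of distance, and concatenating solutions of geometrically growing length, as for the minimum latency problem~\cite{Blum}. Our proofs are self-contained.

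\subsection{Overview of the paper}

Section~\ref{sec:reduction} reduces the problem to waking a constant fraction of the robots. Section~\ref{sec:lp} gives the relaxation. Section~\ref{sec:amp} constructs amplifiers, and Section~\ref{sec:round} contains the rounding algorithm. Section~\ref{sec:app} proves Theorems~\ref{thm:allk} and~\ref{thm:degree}.

\section{Reduction from Freeze-Tag to Partial Freeze-Tag}
\label{sec:reduction}

\subsection{Trading degree for length}

In a directed graph $G$ on robots, the \emph{load} of a walk is the sum of $\deg^+_G(u)\cdot d(u,v)$ over its edges $(u,v)$. Here $\deg^+_G(u)$ is the out-degree of $u$.

\begin{lemma}\label{lem:chain}
Given $G$ and a vertex $r$, we can compute in polynomial time a wake-up tree rooted at $r$ on the vertices reachable from $r$. The wake-up time of each $v$ is at most twice the minimum load of a walk from $r$ to $v$.
\end{lemma}

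\begin{proof}
Take a shortest-path arborescence with respect to load. Let $u$ have children $c_1,\dots,c_q$, sorted by increasing distance from $u$. Replace the edges to them by the path $u,c_1,\dots,c_q$. By the triangle inequality, the length of this path up to $c_j$ is at most
\[
d(u,c_1)+\sum_{i<j}\big(d(u,c_i)+d(u,c_{i+1})\big)\le(2j-1)\,d(u,c_j)\le 2\deg^+_G(u)\,d(u,c_j).
\]
After doing this for all $u$, each vertex has edges only to its first child and to its next sibling. The root has no sibling.
\end{proof}

\subsection{A constant fraction suffices}

Sections~\ref{sec:lp} to~\ref{sec:round} prove the following theorem.

\begin{theorem}\label{thm:partial}
For every fixed $\eps>0$ there is an integer $c$ with the following property. Given $k\le n$, we can compute in expected time $n^{O(\log^\eps n)}$ a wake-up tree with at least $k/c$ robots and height at most $c\cdot\OPT_k$.
\end{theorem}

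Theorem~\ref{thm:main} is the case $k=n$ of the next lemma.

\begin{lemma}\label{lem:complete}
In the same expected time we can compute a wake-up tree with at least $k$ robots and height $O(\OPT_k)$.
\end{lemma}

\begin{proof}
Let $T$ be the tree from Theorem~\ref{thm:partial}, and let $t$ be its height. The $k$ robots closest to $s$ are within distance $\OPT_k$ of $s$. Join each of them that is missing from $T$ by an edge from a vertex of $T$, using every vertex at most $c$ times. A new edge has length at most $t+\OPT_k$, and all out-degrees are at most $c+2$. Lemma~\ref{lem:chain} gives height at most $2(c+2)(2t+\OPT_k)$.
\end{proof}

\section{Relaxation for Partial Freeze-Tag}
\label{sec:lp}

Fix $k$. Let $B=2^7$, and let $L$ be the integer with $B^L\le k<B^{L+1}$. The relaxation has an integer parameter $R$, which we choose in Section~\ref{sec:round}.

\subsection{The linear program}

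A \emph{trace} with $t\le R$ steps is a sequence
\[
p=\big((i_0,v_0),\dots,(i_t,v_t)\big),\qquad 0=i_0<\dots<i_t\le L,\qquad v_0=s,\quad v_1,\dots,v_t\in V.
\]
It records that a walk is at robot $v_a$ at depth $i_a$, for every $a$. Put $\dep(p)=i_t$ and $\tip(p)=v_t$. For $t\ge1$, put $\ell(p)=d(v_{t-1},v_t)$. Let $p^\circ$ be the trace with no steps.

For a non-empty increasing sequence $I$ of depths greater than $\dep(p)$, let $\Ext(p,I)$ be the set of traces obtained by appending to $p$ one pair for each depth in $I$. We only consider $p$ and $I$ for which this gives at most $R$ steps.

There is a variable $\chi_p\ge0$ for every trace, and a variable $\theta_i$ for every depth. We minimize $\theta_L$ subject to
\begin{align}
\chi_{p^\circ}=1,\qquad 0=\theta_0&\le\theta_1\le\dots\le\theta_L, \label{lp:start}\\
\sum_{q\in\Ext(p,I)}\chi_q&=\chi_p &&\forall p,I, \label{lp:cons}\\
\sum_{q\in\Ext(p,I):\ \tip(q)=v}\chi_q&\le 2B^{-(\max I-\dep(p))}\,\chi_p &&\forall p,I,\ v\in V, \label{lp:pack}\\
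\sum_{q\in\Ext(p^\circ,I)}\chi_q\,\ell(q)&\le\theta_i-\theta_{i'} &&\forall I. \label{lp:len}
\end{align}
In~\eqref{lp:len}, $i'<i$ are the last two entries of the sequence $(0,I)$. Constraint~\eqref{lp:pack} is the packing constraint, imposed below every trace as in~\cite{BLR}. The LP has size $n^{O(R)}$.

\begin{lemma}\label{lem:feasible}
The LP has a solution with $\theta_L\le\OPT_k$.
\end{lemma}

\begin{proof}
Let $T^*$ be a wake-up tree of height $\OPT_k$ with at least $k$ robots. List its first $B^L$ vertices in preorder. For $0\le i\le L$, cut this list into $B^i$ intervals of equal length, the \emph{intervals of depth $i$}. Label each interval by the lowest common ancestor in $T^*$ of its vertices.

A robot $u$ labels at most two intervals of a given depth. Indeed, an interval labeled $u$ either contains $u$ or meets the subtrees of both children of $u$. In the latter case it contains the second child, since it is contiguous in preorder.

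Pick a vertex of the list uniformly at random, and let $X_i$ be the label of the interval of depth $i$ that contains it. Then $X_0=s$, and $X_j$ lies in the subtree of $X_i$ whenever $j\ge i$. Let $\chi_p$ be the probability that $X_{i_a}=v_a$ for all pairs $(i_a,v_a)$ of $p$. Let $\theta_i$ be the expected wake-up time of $X_i$ in $T^*$. Constraints~\eqref{lp:start} and~\eqref{lp:cons} hold, and $\theta_L\le\OPT_k$. Constraint~\eqref{lp:len} holds because $d(X_{i'},X_i)$ is at most the difference of the two wake-up times.

For~\eqref{lp:pack}, let $i=\dep(p)$ and $j=\max I$. Given the interval of depth $i$, the interval of depth $j$ is uniform among $B^{j-i}$ choices, and at most two of them are labeled $v$. The event that defines $\chi_p$ is determined by the interval of depth $i$. Averaging over the intervals in this event gives~\eqref{lp:pack}.
\end{proof}

\subsection{Sampling from the solution}

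Fix an optimal solution. To \emph{extend} a trace $p$ with $\chi_p>0$ to depth $i$, append $(i,v)$ with probability $\chi_q/\chi_p$, where $q$ is the resulting trace. By~\eqref{lp:cons} this is a probability distribution.

A \emph{random extension} consists of zero or more such steps, with depths fixed in advance. Its \emph{gain} is the total increase in depth. It turns $p$ into $q$ with probability $\chi_q/\chi_p$. A \emph{random trace} is a random extension of $p^\circ$. Constraints~\eqref{lp:pack} and~\eqref{lp:len} give the two facts that we use.

\begin{itemize}
\item[(S)] A random extension of gain $\Delta\ge0$ of a fixed trace ends at any given robot with probability at most $2B^{-\Delta}$.
\item[(L)] If $p$ is a random trace of depth $i'$ and $q$ is its extension to depth $i$, then $\E[d(\tip(p),\tip(q))]\le\theta_i-\theta_{i'}$.
\end{itemize}

\section{A local rounding step: amplifiers}
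\label{sec:amp}

In this section $K\ge8$ is a multiple of four, and $N_j=2^{(K/4)^j}$. Thus $N_0=2$, $N_{j+1}=N_j^{K/4}$ and $N_j\le2^{K^j}$. A trace $p$ \emph{has room for scale $j$} if $\chi_p>0$, $\dep(p)+3K^j\le L$, and $p$ has at most $R-j(K+1)$ steps.

\begin{lemma}\label{lem:amp}
For every $j\ge0$ and every trace $p$ with room for scale $j$, there are a number $\lambda_j(p)$ and a random arborescence $A_j(p)$ on $N_j/2$ distinct robots with the following properties.
\begin{enumerate}
\item[(a)] All out-degrees are at most $2j$.
\item[(b)] The distance from $\tip(p)$ to the root, plus the height, is always at most $\lambda_j(p)$.
\item[(c)] If $p$ is a random trace of depth $i$, then $\E[\lambda_j(p)]\le56^j(\theta_{i+3K^j}-\theta_i)$.
\item[(d)] If $p$ is a random extension of gain $\Delta\ge0$ of a fixed trace, then $\Pr[v\in A_j(p)]\le2B^{1-K^j-\Delta}$ for every robot $v$. The probability is over both $p$ and $A_j(p)$.
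\end{enumerate}
We can compute $\lambda_j(p)$ and sample $A_j(p)$ in expected time $n^{O(R)}$.
\end{lemma}

We call $A_j(p)$ an \emph{amplifier}. By (b), all its robots are within distance $\lambda_j(p)$ of $\tip(p)$.

\begin{proof}
We use induction on $j$. For $j=0$, take the single robot $\tip(p)$ and $\lambda_0(p)=0$. Then (d) is (S).

Now let $p$ have room for scale $j+1$. Write $i=\dep(p)$ and $N=N_j$. We will use that $NB^{-K^j}\le1/2$.

\paragraph{One trial.}
Take a perfect $N$-ary tree with levels $0,\dots,K$, and give each node $y$ a trace $p_y$. The root gets an extension of $p$ to depth $i+K^{j+1}$. Every other node gets an independent extension of its parent's trace by one step of gain $K^j$. A node on level $t$ therefore has depth
\[
i_t=i+K^{j+1}+tK^j .
\]
These traces have room for scale $j$, because $i_K+3K^j\le i+3K^{j+1}$. For each node $y$, independently sample an amplifier $A_y=A_j(p_y)$.

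For a leaf with root path $y_0,\dots,y_K$, define its \emph{cost} as
\[
d(\tip(p),\tip(p_{y_0}))+\sum_{t=1}^K d(\tip(p_{y_{t-1}}),\tip(p_{y_t}))+2\sum_{t=0}^K\lambda_j(p_{y_t}).
\]
All leaves have the same expected cost $\mu(p)$. Set $\lambda_{j+1}(p)=8\mu(p)$.

Call a node $y$ \emph{repeated} if $A_y$ shares a robot with $A_z$ for some node $z\ne y$ whose level is at most that of $y$. The amplifiers of non-repeated nodes are pairwise disjoint. Call a leaf \emph{good} if its cost is at most $8\mu(p)$ and its root path has at most $K/2$ repeated nodes. The trial \emph{succeeds} if at least half of the leaves are good.

\paragraph{A trial succeeds with probability at least $1/2$.}
Fix a node $y$, and let $z\ne y$ have at most the level of $y$. Their lowest common ancestor $x$ is $g\ge1$ levels above $y$. For each $g$ there are $N^g$ such nodes $z$, including $x$ itself.

Condition on $p_x$ and $A_z$. Then $p_y$ is still a random extension of $p_x$ of gain $gK^j$. By (d), each of the $N/2$ robots of $A_z$ lies in $A_y$ with probability at most $2B^{-gK^j}$. Hence
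\[
\Pr[y\text{ is repeated}]\le N\sum_{g\ge1}\big(NB^{-K^j}\big)^g\le2N^2B^{-K^j}\le2(4/B)^{K^j}\le\frac1{16}.
\]
The root is never repeated, so a root-to-leaf path has at most $K/16$ repeated nodes in expectation. By Markov's inequality, a leaf violates each of the two conditions with probability at most $1/8$. The expected fraction of leaves that are not good is thus at most $1/4$. A second application of Markov's inequality proves the claim.

\paragraph{Building the amplifier.}
Repeat independent trials until one succeeds. Then, at every repeated inner node, delete all subtrees below it but one. If the surviving child were chosen uniformly, each good leaf would survive with probability at least $N^{-K/2}$. So some choice retains at least $N^{K/2}/2=N_{j+1}^2/2$ good leaves. We find the best choice from the bottom up.

Let $F$ be the union of the root paths of the retained good leaves. A \emph{fork} is a node with at least two children in $F$. Forks are not repeated, so their amplifiers are disjoint. There are at least $(N_{j+1}^2/2-1)/(N-1)$ forks, and each amplifier has $N/2$ robots. Since $N_{j+1}\ge4$, together they have at least
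\[
\tfrac12\big(N_{j+1}^2/2-1\big)\ge N_{j+1}/2
\]
robots.

Make each fork a child of its nearest fork ancestor. This arranges the forks in a tree in which each has at most $N$ children. For each child $z$ of a fork $y$, add an edge from a robot of $A_y$ to the root of $A_z$, using every robot of $A_y$ at most twice. The result is an arborescence on distinct robots. Delete leaves until $N_{j+1}/2$ robots remain, and call the result $A_{j+1}(p)$.

\paragraph{The four properties.}
Out-degrees have grown by at most two, which proves (a).

For (b), consider a path from the root of $A_{j+1}(p)$. It visits the amplifiers of forks that all lie on the root path of one good leaf. Compare it with the following route. Start at $\tip(p)$ and follow the ends of the traces along that root path. At each visited fork $y$, go from $\tip(p_y)$ to the root of $A_y$, follow the path inside $A_y$, and return to $\tip(p_y)$. This detour has length at most $2\lambda_j(p_y)$, so the route is no longer than the cost of the leaf. By the triangle inequality, (b) follows.

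For (c), let $p$ be a random trace and put $\Theta=\theta_{i+3K^{j+1}}-\theta_i$. In a single trial, each $p_{y_t}$ is then a random trace. By (L), the distance terms of the cost have total expectation at most $\Theta$. By induction, the last sum has expectation at most
\[
56^j\sum_{t=0}^K(\theta_{i_t+3K^j}-\theta_{i_t})\le3\cdot56^j\,\Theta,
\]
since each increment of $\theta$ is counted at most three times. Hence $\E[\lambda_{j+1}(p)]\le8(1+6\cdot56^j)\Theta\le56^{j+1}\Theta$.

For (d), note that for each fixed $p$, conditioning on success at most doubles the probability that $v$ lies in some $A_y$. In an unconditioned trial, a node on level $t$ has a trace of total gain $\Delta+K^{j+1}+tK^j$ over the fixed trace. By induction,
\[
\Pr[v\in A_{j+1}(p)]\le2\sum_{t=0}^K N^t\cdot2B^{-\Delta-K^{j+1}-tK^j}\le8B^{-\Delta-K^{j+1}}\le2B^{1-K^{j+1}-\Delta}.
\]

\paragraph{Running time.}
All numbers $\mu(p)$ can be computed by summing over traces. A trial has at most $2N^K\le2\cdot2^{K^{j+1}}\le2n$ nodes, and we need at most two trials in expectation. The recursion has depth at most $R$, so the expected time is $n^{O(R)}$.
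\end{proof}

\section{Rounding the relaxation}
\label{sec:round}

We now prove Theorem~\ref{thm:partial}.

\subsection{Parameters}

Let $m=\lceil1/\eps\rceil$ and $\gamma=1/(6\cdot8^m)$. Fix an integer $H\ge28/\gamma$ such that $1+(28/\gamma)\ln h\le\gamma h/2$ for all $h\ge H$. These constants depend only on $\eps$. If $L<H$, then $k<B^H$, and the tree consisting of $s$ alone proves the theorem. So assume $L\ge H$.

Define
\[
h_0=L,\qquad h_{i+1}=h_i-\lfloor\gamma h_i/14\rfloor,
\]
and let $J\ge1$ be the first index with $h_J<H$. For $i<J$ we have
\begin{equation}\label{eq:stages}
h_{i+1}\le(1-\gamma/28)\,h_i
\qquad\text{and}\qquad
J-i\le1+(28/\gamma)\ln h_i\le\gamma h_i/2 .
\end{equation}
The first bound uses $\gamma h_i\ge28$. The second follows from the first and from $h_{J-1}\ge1$.

For $i<J$, let $K_i$ be the largest multiple of four with $K_i^m\le h_i/6$. Since $(h_i/6)^{1/m}\ge8$, we have $K_i\ge8$ and $K_i\ge\frac12(h_i/6)^{1/m}$. Therefore
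\begin{equation}\label{eq:K}
(K_i/4)^m\ge\gamma h_i\qquad\text{and}\qquad 3K_i^m\le h_i/2 .
\end{equation}
We solve the LP with $R=J+m(K_0+1)$. Note that $R=O(\log L+L^{1/m})=O(\log^\eps n)$.

Finally, set
\[
\beta_0=1,\qquad \beta_i=2^{J-i}\quad(1\le i\le J),\qquad M_i=\beta_iB^{L-h_i}\quad(0\le i\le J).
\]
The number $\beta_i$ is the surplus of branches in stage $i$. The ratio $M_{i+1}/M_i$ equals $2^{J-1}B^{h_0-h_1}$ for $i=0$, and $B^{h_i-h_{i+1}}/2$ otherwise. It is a positive integer. Since $B^{h_i-h_{i+1}}\le2^{\gamma h_i/2}$, \eqref{eq:stages} gives
\begin{equation}\label{eq:branch}
M_{i+1}/M_i\le2^{\gamma h_i}.
\end{equation}

\subsection{Rounding algorithm}

The \emph{backbone} is a rooted tree with levels $0,\dots,J$, in which every node on level $i<J$ has $M_{i+1}/M_i$ children. Level $i$ thus has $M_i$ nodes, and the total size is polynomial in $n$. We construct a directed graph $G$ on the robots as follows.

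\begin{enumerate}
\item Give the root of the backbone the trace $p^\circ$. Give each node $y$ on level $i\ge1$ a trace $p_y$ by independently extending its parent's trace to depth $L-h_i$.

\item For each node $y$ on level $i<J$, independently sample $A_y=A_m(p_y)$ from Lemma~\ref{lem:amp} with $K=K_i$, and put $\lambda_y=\lambda_m(p_y)$. For each leaf $y$, let $A_y$ be the single robot $\tip(p_y)$, and put $\lambda_y=0$.

\item Let $G$ be the union of all $A_y$. For every child $z$ of every node $y$, add an edge from a robot of $A_y$ to the root of $A_z$. The tail of this edge is chosen by a fixed rule that depends only on $A_y$ and on the position of $z$ among its siblings. The rule uses each robot of $A_y$ at most twice.

\item Add an edge from $s$ to the root of the amplifier of the backbone's root. Discard loops and duplicate edges.
\end{enumerate}

In Step~2 the traces have room for scale $m$, by~\eqref{eq:K} and the choice of $R$. Step~3 is possible by~\eqref{eq:branch}, because an amplifier on level $i$ has at least $2^{\gamma h_i}/2$ robots by~\eqref{eq:K}.

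\subsection{Analysis of the degrees}

Let $Z_v$ be the number of backbone nodes $y$ with $v\in A_y$. By Lemma~\ref{lem:amp}(a),
\begin{equation}\label{eq:deg}
\deg^+_G(v)\le1+(2m+2)Z_v .
\end{equation}
We need a bound on $Z_v$ that stays valid after we reveal the lengths along one branch.

\begin{lemma}\label{lem:mult}
Fix a root-to-leaf path $y_0,\dots,y_J$ of the backbone and an index $a$. Condition on the traces $p_{y_0},\dots,p_{y_J}$ and on the amplifier $A_{y_a}$. Then $\E[Z_v]\le9$ for every robot $v$.
\end{lemma}

\begin{proof}
Put $\eta_j=B^{1-\gamma h_j}$ for $j<J$, and $\eta_J=1$. Let $z\ne y_a$ be a node on level $j$, and let $y_i$ be its lowest ancestor on the path, possibly $z$ itself. Under the conditioning, $p_z$ is a random extension of $p_{y_i}$ of gain $h_i-h_j$, and $A_z$ is sampled afresh. By Lemma~\ref{lem:amp}(d) and~\eqref{eq:K}, or by (S) if $j=J$,
\[
\Pr[v\in A_z]\le2\eta_jB^{-(h_i-h_j)} .
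\]
The node $y_i$ has $M_j/M_i=(\beta_j/\beta_i)B^{h_i-h_j}$ descendants on level $j$. Counting one for $y_a$, we get
\[
\E[Z_v]\le1+2\sum_{j=0}^J\beta_j\eta_j\sum_{i=0}^j\frac1{\beta_i}\le1+6\sum_{j=0}^J\beta_j\eta_j .
\]
We have $\beta_J\eta_J=1$. For $j<J$, \eqref{eq:stages} and $\gamma h_j\ge28$ give
\[
\beta_j\eta_j\le2^{\gamma h_j/2+7-7\gamma h_j}\le2^{-\gamma h_j}\le4^{-(J-j)} .
\]
The last sum is therefore at most $4/3$.
\end{proof}

\subsection{Analysis of the lengths}

\begin{lemma}\label{lem:load}
There is a constant $c_1$, depending only on $\eps$, with the following property. For every leaf $y$ of the backbone, the minimum load of a walk in $G$ from $s$ to $\tip(p_y)$ has expectation at most $c_1\theta_L$.
\end{lemma}

\begin{proof}
Let $y_0,\dots,y_J=y$ be the root path of $y$, and write $d_i=d(\tip(p_{y_i}),\tip(p_{y_{i+1}}))$. Consider the walk that goes from $s$ to the root of $A_{y_0}$, continues inside $A_{y_0}$ to the edge added for $y_1$, enters $A_{y_1}$, and so on. It ends at $\tip(p_y)$.

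Fix $i<J$, and condition on the traces along the path and on $A_{y_i}$. This determines the part of the walk inside $A_{y_i}$, including the robot from which it leaves. By Lemma~\ref{lem:amp}(b), this part has length at most $\lambda_{y_i}$, and the leaving edge has length at most $\lambda_{y_i}+d_i+\lambda_{y_{i+1}}$. Both bounds are determined by the conditioning.

By Lemma~\ref{lem:mult} and~\eqref{eq:deg}, the tail of each of these edges has conditional expected out-degree at most $18m+19\le37m$. Their conditional expected load is thus at most $37m(2\lambda_{y_i}+d_i+\lambda_{y_{i+1}})$. In the same way, the first edge of the walk contributes at most $37m\lambda_{y_0}$. The expected load of the walk is at most
\[
37m\sum_{i<J}\big(3\,\E[\lambda_{y_i}]+\E[d_i]\big).
\]

Each $p_{y_i}$ is a random trace, so (L) gives $\sum_{i<J}\E[d_i]\le\theta_L$. By Lemma~\ref{lem:amp}(c),
\[
\E[\lambda_{y_i}]\le56^m\big(\theta_{L-h_i+3K_i^m}-\theta_{L-h_i}\big).
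\]
By~\eqref{eq:K}, an increment $\theta_b-\theta_{b-1}$ occurs on the right only if $L-b<h_i\le2(L-b)$. By~\eqref{eq:stages}, this holds for at most $1+(28/\gamma)\ln2\le28/\gamma$ indices $i$. Hence $\sum_{i<J}\E[\lambda_{y_i}]\le56^m(28/\gamma)\theta_L$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
Call a leaf $y$ of the backbone \emph{useful} if the robot $v=\tip(p_y)$ satisfies $Z_v\le72$ and is reached from $s$ by a walk of load at most $8c_1\theta_L$. By Lemmas~\ref{lem:mult} and~\ref{lem:load} and Markov's inequality, a leaf is useful with probability at least $3/4$. So with probability at least $1/2$, at least half of the $M_J$ leaves are useful. In that case they end at no fewer than
\[
\frac{M_J}{144}\ge\frac{B^{L-H}}{144}\ge\frac{k}{144\,B^{H+1}}
\]
distinct robots.

Apply Lemma~\ref{lem:chain} to $G$ with root $s$, and delete all robots whose wake-up time exceeds $16c_1\theta_L$. The ends of the useful leaves remain. If fewer than $M_J/144$ robots remain, repeat the rounding. The expected number of attempts is at most two. The final tree has height at most $16c_1\OPT_k$ by Lemma~\ref{lem:feasible}, and the expected running time is $n^{O(R)}=n^{O(\log^\eps n)}$.
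\end{proof}

\section{Applications}
\label{sec:app}

\subsection{All values of $k$ at once}

\begin{lemma}\label{lem:merge}
Let $W$ and $T$ be wake-up trees. Suppose that $T$ has height at most $t$, and that all robots of $W$ are within distance $t$ of $s$. In polynomial time we can extend $W$ to a wake-up tree that also contains the robots of $T$, increasing its height by at most $6t$.
\end{lemma}

\begin{proof}
Delete from $T$ every edge whose head is in $W$. This leaves disjoint arborescences, each rooted at a robot of $W$ and containing no other robot of $W$. By Lemma~\ref{lem:chain}, we turn each of them into a wake-up tree with the same root and height at most $4t$. Each root now has at most one child.

The tree $W$ has $2|W|-1$ positions for children, of which $|W|-1$ are occupied. So we can assign to every $v\in W$ its own free position, say at a robot $u$. If $v$ is one of the roots and has a child $x$, attach the subtree of $x$ at this position. Since $d(u,x)\le2t+d(v,x)$, the height grows by at most $2t+4t$.
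\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allk}]
Compute a tree $T_k$ from Lemma~\ref{lem:complete} for every $k$. Let $t_k$ be its height, rounded up to a power of two unless it is zero. Start with $W=\{s\}$, and go through the distinct values of $t_k$ in increasing order. For each value, use Lemma~\ref{lem:merge} to add the largest tree that has this value.

After the value $t_k$ has been processed, $W$ has at least $k$ robots and height at most $12t_k=O(\OPT_k)$. Later steps do not change existing wake-up times. The final tree spans $V$ by the case $k=n$.
\end{proof}

\subsection{Degree-Bounded Minimum Diameter Spanning Tree}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
We may assume that $n\ge3$ and $b_v\le n$. Let $D$ be the optimal diameter, and fix any point $s$. Replace each point $v$ by a group of $b_v$ robots at the same location. One robot in the group of $s$ is the source.

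Arranging the group of $v$ in a path of length zero leaves at least $b_v$ free positions for children. The optimal tree, rooted at $s$, therefore yields a spanning wake-up tree of height at most $D$. By Theorem~\ref{thm:main} we find one of height at most $\alpha D$. Contract the groups and take a shortest-path arborescence from $s$. It has height at most $\alpha D$, and each $v$ has at most $2b_v\le6(b_v-2)$ children.

Sort the children of $v$ by distance from $v$, and split them into at most $b_v-2$ runs of at most six consecutive children. Replace the edges to each run by a path that starts at $v$. As in Lemma~\ref{lem:chain}, distances from the root grow by a factor of at most $11$. Each $v$ now has one incoming edge at most, one edge to a sibling at most, and at most $b_v-2$ edges to its own runs. Its degree is at most $b_v$, and the diameter is at most $22\alpha D$.
\end{proof}

\begin{thebibliography}{99}

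\bibitem{ABFMS}
E.~M. Arkin, M.~A. Bender, S.~P. Fekete, J.~S.~B. Mitchell, and M.~Skutella.
The Freeze-Tag Problem: How to wake up a swarm of robots.
\emph{Algorithmica}, 46(2):193--221, 2006. Preliminary version in SODA 2002.

\bibitem{ABGHM}
E.~M. Arkin, M.~A. Bender, D.~Ge, S.~He, and J.~S.~B. Mitchell.
Improved approximation algorithms for the freeze-tag problem.
In \emph{SPAA}, 2003.

\bibitem{BLR}
\'E.~Bamas, S.~Li, and L.~Rohwedder.
Randomized rounding over dynamic programs.
arXiv preprint, November 2025.

\bibitem{BR}
\'E.~Bamas and L.~Rohwedder.
Better trees for Santa Claus.
In \emph{STOC}, 2023.

\bibitem{BCG}
M.~Bateni, M.~Charikar, and V.~Guruswami.
MaxMin allocation via degree lower-bounded arborescences.
In \emph{STOC}, 2009.

\bibitem{Blum}
A.~Blum, P.~Chalasani, D.~Coppersmith, W.~Pulleyblank, P.~Raghavan, and M.~Sudan.
The minimum latency problem.
In \emph{STOC}, 1994.

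\bibitem{BCGH}
N.~Bonichon, A.~Casteigts, C.~Gavoille, and N.~Hanusse.
Freeze-Tag in $L_1$ has wake-up time five.
arXiv:2402.03258, 2024.

\bibitem{Return}
N.~Bonichon, C.~Gavoille, N.~Hanusse, G.~Le Bouder, T.~Marc\'e, and N.~Morawietz.
Freeze-Tag with return.
arXiv:2606.21985, 2026.

\bibitem{GKR}
N.~Garg, G.~Konjevod, and R.~Ravi.
A polylogarithmic approximation algorithm for the group Steiner tree problem.
\emph{Journal of Algorithms}, 37(1):66--84, 2000.

\bibitem{Guo}
X.~Guo, G.~Kortsarz, B.~Laekhanukit, S.~Li, D.~Vaz, and J.~Xian.
On approximating degree-bounded network design problems.
\emph{Algorithmica}, 84, 2022.

\bibitem{KLS}
J.~K\"onemann, A.~Levin, and A.~Sinha.
Approximating the degree-bounded minimum diameter spanning tree problem.
\emph{Algorithmica}, 41:117--129, 2005.

\bibitem{Rothvoss}
T.~Rothvo{\ss}.
Directed Steiner tree and the Lasserre hierarchy.
arXiv:1111.5473, 2011.

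\end{thebibliography}

\end{document}
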